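\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbC}{\mathbb C}
\newcommand{\oM}{\overline{\mathcal M}}
\def\d{{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Jac}{\mathrm{Jac}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

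\title[Quantum Nambu brackets and Lax equations]{Quantum Nambu brackets and Lax equations for Landau--Ginzburg models in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We quantize the action of volume-preserving vector fields on functions in every dimension. In dimension $2$ the result is the Moyal bracket. In higher dimensions, where the Lie algebra itself is rigid, it is a nontrivial deformation that is nonlinear in the function and closes with field-dependent parameters. We then prove that the Dubrovin--Zhang hierarchy of a Landau--Ginzburg model in any number of variables consists, in all genera, precisely of the corresponding Lax equations for a deformed superpotential. This extends the Gelfand--Dickey description of the $A_r$ hierarchies to all isolated hypersurface singularities.
\end{abstract}


\maketitle

\section{Introduction}

The {\it Dubrovin--Zhang hierarchy} of a cohomological field theory (CohFT) is a system of evolutionary PDEs that governs its total descendent potential~\cite{DZ01,BPS12}. For Witten's $r$-spin theory it is the Gelfand--Dickey hierarchy~\cite{FSZ10}, which can be described without mentioning curves: it consists of the {\it Lax equations}
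\begin{gather}\label{eq:GD}
\frac{\d L}{\d t}=\eps^{-1}[A,L]
\end{gather}
that preserve the form of the operator $L=(\eps\d_x)^r+\sum_{i\le r-2}f_i(\eps\d_x)^i$. The symbol of $L$ is the miniversal deformation of the singularity $p^r$.

\medskip

The problem of quantizing the dispersionless Lax equations of other Frobenius manifolds goes back to Dubrovin~\cite[Lecture~6]{Dub96} (see also~\cite{CvdLPS14}). Brauer and Buryak~\cite{BrB20} proposed to obtain Lax operators from open descendent potentials, and they constructed these operators to first order in $\eps$. Open potentials in all genera were then defined in~\cite{ABB22}. Lax descriptions are known for simple singularities, through the Drinfeld--Sokolov hierarchies~\cite{FJR13}, and were recently obtained for all rational superpotentials in one variable~\cite{CvdLS26}.

\medskip

In the approach of~\cite{BrB20} the symbol of the Lax operator is the derivative of the disk potential with respect to a single boundary variable. However, the superpotentials $F(p_1,\ldots,p_k)$ of singularity theory and mirror symmetry depend on several variables, as do the disk potentials of~\cite{Gro10,GKT22}. Already for $E_6$, $E_7$, $E_8$ the open WDVV equations have no homogeneous polynomial solution~\cite{BB21}. For $k$ variables the role of Hamiltonian vector fields on the $(p,x)$-plane is played by divergence-free vector fields on a space of dimension $n=k+1$. These generate {\it Nambu mechanics}~\cite{Nam73,Tak94}; for dispersionless hierarchies of this kind see~\cite{Guh98}. An analog of~\eqref{eq:GD} therefore requires a quantization of Nambu mechanics. This is an old problem with a well-known obstacle: for $n\ge 3$ the Lie algebra of divergence-free vector fields is rigid~\cite{LR96,CHT10}. The Zariski quantization of~\cite{DFST97} avoids the obstacle by enlarging the algebra of functions.

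\medskip

In this paper we keep the space of functions, and we let the deformed action be nonlinear. For every affine or Stein manifold with a volume form we construct a deformation $\delta_XW$ of the action of divergence-free vector fields $X$ on functions $W$, together with an invariant trace (Theorem~\ref{theorem:quantization}). The transformations $\delta_X$ are closed under commutators, with parameters depending on $W$. On $\mbC^n$ they are given by integrals over a product of $n$ double ramification (DR) cycles, and
\begin{gather}\label{eq:first order}
\delta_XW=X(W)+\frac{\eps^2}{24}\dv\Big(\sum_{a,b}\mathrm{Cof}^{ab}\,\d_a\d_bX\Big)+O(\eps^4),
\end{gather}
where $\mathrm{Cof}$ is the cofactor matrix of the Hessian of $W$. We then prove that the hierarchy of a Landau--Ginzburg model with superpotential $F$ consists of exactly those flows that have the form
\begin{gather}\label{eq:Lax}
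\frac{\d W}{\d t}=\delta_XW,\qquad W=F+O(\eps^2)
\end{gather}
(Theorem~\ref{theorem:Lax}). Here $W$ and $X$ are defined globally in $p$, their coefficients are differential polynomials, and the base point need not be semisimple. This covers every isolated hypersurface singularity with any primitive form, and the mirrors of projective spaces. Both theorems follow from a Bohr--Sommerfeld rule for DR cycles (Theorem~\ref{theorem:BS}).

\begin{remark}
The relation between a product of two DR cycles and the Moyal product is due to Buryak and Rossi~\cite{BR21}, as is the use of the exponent of the theta class as a partial CohFT. We also use Givental's linear action on cones~\cite{Giv04}. Our constructions are formal in~$\eps$. They address the Lax description asked for in~\cite[Section~4]{BrB20}, but not the geometric construction of open invariants expected there.
\end{remark}

\section{Landau--Ginzburg models and their hierarchies}

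This section fixes the notation for the DR hierarchy and for stationary phase expansions, and specifies the CohFTs that we consider.

\subsection{The double ramification hierarchy}

Let $c$ be a CohFT on a space $V$ with a basis $e_1,\ldots,e_N$, a metric $\eta$, and the flat unit $e_1$. We label the marked points by $0,\ldots,m$ and use $\eta$ at the point $0$ to view $c_{g,m+1}$ as a map $V^{\otimes m}\to H^*(\oM_{g,m+1})\otimes V$. Repeated Greek indices are summed. The shift $c^u$ of $c$ by $u=u^\alpha e_\alpha$ is a CohFT over $\cR:=\mbC[[u^2,\ldots,u^N]]$. Denote its product by $e_\alpha\circ e_\beta=c^\gamma_{\alpha\beta}e_\gamma$. Our ring of differential polynomials is
$$
\cA:=\cR[u^1][u^\alpha_l,\ l\ge 1],\qquad u^\alpha_l=\d_x^lu^\alpha,\qquad\deg u^\alpha_l=l.
$$

For numbers $a_1,\ldots,a_m$ put $a_0:=-\sum a_i$ and
$$
\theta(a):=\frac12\sum_{i=0}^ma_i^2\psi_i-\frac12\sum_Da_D^2[D]\in H^2(\oM_{g,m+1}),
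$$
where $D$ runs over the separating boundary divisors and $a_D$ is the sum of the $a_i$ on one side of the node. If $a_m=0$, then $\theta(a)$ is a pullback under the map forgetting the point $m$. We have (\cite{Hai13}, \cite[Section~2]{BR21})
\begin{gather}\label{eq:Hain}
\lambda_g\frac{\theta(a)^g}{g!}=\lambda_g\DR_g(a_0,\ldots,a_m),\qquad\lambda_g\theta(a)^{g+1}=0.
\end{gather}
For vectors $a_i=(a_i^1,\ldots,a_i^n)$ let $\Theta_g(a):=\prod_{l=1}^n\theta(a^l)^g/g!$. In an $m$-linear expression in functions of $y\in\mbC^n$, the symbol $\Theta_g(\d)$ means that $a_i^l$ is replaced by $\d/\d y_l$ acting on the $i$-th argument. For a $V$-valued function $u(y)$ define
\begin{gather}\label{eq:J}
J:=ze_1+u+\sum_{2g-1+m>0}\frac{\eps^{2g}}{m!}\int_{\oM_{g,m+1}}\frac{\lambda_g}{z-\psi_0}\Theta_g(\d)\,c_{g,m+1}(u,\ldots,u).
\end{gather}

For $n=1$ and $y=x$, the coefficient $g_{\beta,d}\in\cA[[\eps^2]]$ of $z^{-d-1}$ in $\eta(e_\beta,J)$ is a Hamiltonian density of the {\it DR hierarchy}
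$$
\frac{\d u^\alpha}{\d t^\beta_d}=\eta^{\alpha\mu}\d_x\frac{\delta}{\delta u^\mu}\int g_{\beta,d}\,dx,\qquad 1\le\beta\le N,\quad d\ge 0.
$$
All the coefficients of $J$ are conserved densities of these flows~\cite{Bur15}. The DR hierarchy becomes the Dubrovin--Zhang hierarchy after a Miura transformation $w=u+O(\eps^2)$~\cite{BLS24,BSS25}, so we can work in the variables $u^\alpha$.

\medskip

Define $S\in\mathrm{End}(V)\otimes\cR[u^1][[z^{-1}]]$ by $Se_\alpha:=\frac{\d}{\d u^\alpha}J|_{\eps=0}$. Then $J|_{\eps=0}=zSe_1$ and $z\frac{\d S}{\d u^\beta}e_\alpha=S(e_\alpha\circ e_\beta)$. Let $\Theta'_g$ be the sum of those monomials of $\Theta_g$ that involve each of the vectors $a_1,\ldots,a_m$. The undifferentiated arguments in~\eqref{eq:J} shift the CohFT, and the comparison of descendents with ancestors~\cite{KM98,Giv01} gives
\begin{gather}\label{eq:G}
J=zSG,\qquad G:=e_1+\frac1z\sum_{g\ge 1,\,m\ge 0}\frac{\eps^{2g}}{m!}\int_{\oM_{g,m+1}}\frac{\lambda_g}{z-\psi_0}\Theta'_g(\d)\,c^u_{g,m+1}(u,\ldots,u).
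\end{gather}
Here the derivatives act only on the $m$ arguments. At each order in $\eps$ the vector $G=G^\alpha e_\alpha$ is a polynomial in $z^{-1}$.

\subsection{Stationary phase}

Let $\Lambda$ be a commutative $\mbC$-algebra. Suppose that $\Phi\in\Lambda[[y_1,\ldots,y_n]]$ has no linear part and has an invertible Hessian $H$ at $0$. Choose a square root of $\det H$, extending $\Lambda$ if necessary, and put
$$
\langle f\rangle_\Phi:=(\det H)^{-1/2}\exp\Big(-\frac z2\sum_{a,b}(H^{-1})^{ab}\d_a\d_b\Big)\big(e^{\Phi_{\ge 3}/z}f\big)\Big|_{y=0}=\frac{f(0)}{\sqrt{\det H}}+O(z).
$$
This is the normalized expansion of $\int e^{(\Phi-\Phi(0))/z}f\,d^ny$. We extend it linearly over $z^{\pm1}$ and $\eps$, and we use its standard properties. It depends only on the volume form and not on the coordinates, it vanishes if $f=\dv B+z^{-1}B(\Phi)$ for a vector field $B$, and it satisfies Fubini's theorem. Finally, if $\widetilde\Phi$ is a formal perturbation of $\Phi$ that changes the critical value by $\sigma$, then
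\begin{gather}\label{eq:perturbation}
\big\langle e^{(\widetilde\Phi-\Phi)/z}f\big\rangle_\Phi=e^{\sigma/z}\langle f\rangle_{\widetilde\Phi},
\end{gather}
where the right-hand side is computed at the perturbed critical point.

\subsection{Landau--Ginzburg models}

Let $Y$ be a connected smooth affine variety or Stein manifold of dimension $k$, with a volume form $\omega_Y$. Put $\cO:=\cO(Y)[[u^2,\ldots,u^N]]$. For $F\in u^1+\cO$ write $\phi_\alpha:=\d F/\d u^\alpha$.

\begin{definition}\label{definition:LG}
We call $(Y,\omega_Y,F)$ a {\it Landau--Ginzburg model} of $c$ if the following holds.
\begin{enumerate}
\item The function $F|_{u=0}$ has finitely many critical points, and the functions $\phi_\alpha|_{u=0}$ form a basis of its Jacobian ring.
\item There are vector fields $B_{\alpha\beta}$ on $Y$, with coefficients in $\cO$, such that
\begin{gather}\label{eq:Saito}
\phi_\alpha\phi_\beta=c^\gamma_{\alpha\beta}\phi_\gamma+B_{\alpha\beta}(F),\qquad\frac{\d^2F}{\d u^\alpha\d u^\beta}=\dv B_{\alpha\beta}.
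\end{gather}
\item Over an algebraic closure of the fraction field of $\cR$, the critical points $q_1,\ldots,q_N$ of $F$ have nonzero Hessian determinants $\Delta_i$. Write $w^{(i)}:=w^\alpha\phi_\alpha(q_i)$ for the components of a vector $w$ in the basis of idempotents. The squared lengths of the idempotents are $\Delta_i^{-1}$, and $c^u$ is obtained from its topological part by the action~\cite{Giv01,PPZ15} of the matrix $R(z)$ defined by
\begin{gather}\label{eq:R}
\langle\phi_\alpha\rangle_F=\Delta_i^{-1/2}\big(R^{-1}(-z)e_\alpha\big)^{(i)}\quad\text{at the point $q_i$}.
\end{gather}
\end{enumerate}
\end{definition}

By condition (1) and induction on the order in $u$, the ring $\Jac:=\cO/(d_YF)$ is a free $\cR$-module with basis $\phi_\alpha$, and the complex of forms with the differential $d_YF\wedge$ is exact below the top degree. Condition (3) is Givental's definition of the higher genus theory. For homogeneous models it follows from the genus $0$ data by Teleman's theorem~\cite{Tel12}. The trivial CohFT has the model $Y=\mathrm{pt}$, $F=u^1$.

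\begin{remark}
Equations~\eqref{eq:Saito} are a version of the open WDVV equations with $k$ boundary variables. Indeed, a solution $F^o(u,s)$ of the latter gives the solution $F=\frac{\d F^o}{\d s}$, $B_{\alpha\beta}=\frac{\d^2F^o}{\d u^\alpha\d u^\beta}\frac{\d}{\d s}$.
\end{remark}

\begin{example}
Take the miniversal deformation $F$ of an isolated hypersurface singularity in $k\ge 2$ variables, and a primitive form~\cite{Sai83,Sai89}. After a $u$-dependent change of coordinates this form is $d^kp$. Then~\eqref{eq:Saito} is Saito's equation for the primitive form, written in the Brieskorn lattice $\Omega^k/dF\wedge d\Omega^{k-2}$. We get a model of the Saito--Givental CohFT with $Y$ a ball. The base point may be any Morse member of the deformation, or any other member to which the CohFT extends. For a simple singularity we can take $Y=\mbC^k$, a polynomial $F$, and the singularity itself as the base point~\cite{FJR13}.
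\end{example}

\begin{example}
For $\mathbb P^k$ take $Y=(\mbC^*)^k$ with the invariant volume form, $F_0=p_1+\ldots+p_k+(p_1\cdots p_k)^{-1}$, and $\phi^0_\alpha=p_1\cdots p_{\alpha-1}$. Work modulo the expressions $\dv B+z^{-1}B(F_0)$ with $B$ polynomial in $z^{-1}$. Dividing by $dF_0$, we can choose $F$ order by order in $u$ so that
$$
e^{(F-F_0)/z}=1+z^{-1}u^\alpha\phi^0_\alpha+\sum_{j\ge 2}z^{-j}\vartheta^\alpha_j(u)\phi^0_\alpha.
$$
This is the normalization of~\cite{Bar00,LLS13}. By~\cite{Bar00} the right-hand side is annihilated by $z\d_\alpha\d_\beta-c^\gamma_{\alpha\beta}\d_\gamma$, where $c$ is the Gromov--Witten theory of $\mathbb P^k$. Hence $\d_\alpha\d_\beta F+z^{-1}(\phi_\alpha\phi_\beta-c^\gamma_{\alpha\beta}\phi_\gamma)=\dv B+z^{-1}B(F)$ for some $B$. The exactness of $d_YF\wedge$ removes the negative powers of $z$ from $B$, which gives~\eqref{eq:Saito}. Condition (3) holds by~\cite{Giv01,Tel12}.
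\end{example}

\section{A Bohr--Sommerfeld rule for double ramification cycles}

We show here that the stationary phase expansions of the densities~\eqref{eq:G} satisfy universal equations. These depend neither on the model nor on $n$.

\subsection{Bohr--Sommerfeld series}

Let $\sum b_gt^{2g}:=\frac{t/2}{\sin(t/2)}$. For $E\in\Lambda[[s,\eps^2]]$ with $E(0)=O(\eps^2)$ and $E'(0)$ invertible, put
$$
\Sigma_\eps(E):=\frac1z\sum_{g\ge 0}b_g\eps^{2g}\d_s^{2g-1}e^{E(s)/z}\Big|_{s=0},\qquad\d_s^{-1}\big(fe^{E/z}\big):=ze^{E/z}\sum_{l\ge 0}\Big(-\frac{z}{E'}\d_s\Big)^l\frac{f}{E'}.
$$
For $\eps=\sqrt{-1}\,\hbar$ this is the Euler--Maclaurin expansion of $-\frac{\hbar}{z}\sum_{m\ge 0}e^{E((m+1/2)\hbar)/z}$, a sum over Bohr--Sommerfeld energy levels. Denote by $\cL_\eps\subset\Lambda((z))[[\eps^2]]$ the set of all such series. It is stable under multiplication by $e^{\sigma/z}$ with $\sigma=O(\eps^2)$. Rescaling $s$, we get
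\begin{gather}\label{eq:scaling}
a\cL_\eps=\cL_{a\eps},\qquad a\in\Lambda^\times.
\end{gather}
In particular $-\cL_\eps=\cL_\eps$, so the choices of square roots will not matter. By the {\it higher polar part} of a Laurent series we mean the sum of its terms with $z^{-l}$, $l\ge 2$.

\begin{lemma}\label{lemma:equations}
A series $f=\sum\eps^{2g}f_g(z)$ with $f_0\in\Lambda[[z]]^\times$ belongs to $\cL_\eps$ if and only if, for all $g\ge 1$, the higher polar part of $f_g$ equals $\Pi_g(f_0,\ldots,f_{g-1})$. Here $\Pi_g$ is a universal polynomial in $z^{-1}$, $f_0(0)^{-1}$, and the coefficients of $f_0,\ldots,f_{g-1}$. We have $\Pi_1=\frac{1}{24f_0(0)z^2}$.
\end{lemma}
\begin{proof}
Write $E=\sum\eps^{2g}E_g$ and $f=\Sigma_\eps(E)$. Then $f_0(0)=1/E_0'(0)$. For $l\ge 1$ the coefficient of $z^l$ in $f_0$ is an invertible multiple of $E_0^{(l+1)}(0)$ plus terms with lower derivatives. So $E_0\mapsto f_0$ is a bijection onto $\Lambda[[z]]^\times$. For $g\ge 1$ the series $E_g$ enters $f_g$ only through the term $z^{-2}\d_s^{-1}(E_ge^{E_0/z})|_{s=0}$, which is a triangular isomorphism $\Lambda[[s]]\to z^{-1}\Lambda[[z]]$. Thus the part of $f_g$ in $z^{-1}\Lambda[[z]]$ is arbitrary and determines $E_g$, while the higher polar part is determined by $E_0,\ldots,E_{g-1}$. For $g=1$ the latter is $b_1E_0'(0)z^{-2}$.
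\end{proof}

\subsection{Sums over rooted trees}

Let $A$ be a vector space with an element $e$, and let $C$ be a system of $S_m$-equivariant maps $C_{g,m+1}\colon A^{\otimes m}\to H^*(\oM_{g,m+1})\otimes A$. Consider an $A$-valued series $t(z)=\sum_{l\ge0}t_lz^l$ depending on formal parameters, one of which is $\eps$, such that $t_0$ and $t_1$ vanish when the parameters do. Put
$$
J_C(t):=ze+t(-z)+\sum_{2g-1+m>0}\frac{\eps^{2g}}{m!}\int_{\oM_{g,m+1}}\frac{\lambda_g}{z-\psi_0}C_{g,m+1}(t(\psi_1),\ldots,t(\psi_m)).
$$
For $R\in 1+z\,\mathrm{End}(A)[[z]]$ define $R.C$ as the sum over stable trees, rooted at the point $0$, with the following decorations. The vertices carry $C$, the output carries $R(-\psi_0)$, and the inputs carry $R^{-1}(\psi_i)$. An edge carries $\frac{1-R^{-1}(\psi')R(-\psi'')}{\psi'+\psi''}$, where $\psi'$ is on the side of the root. Each vertex may also have extra inputs $\psi(1-R^{-1}(\psi))e$, which are forgotten. Since $\lambda_g$ vanishes outside compact type, for a CohFT this agrees with Givental's action after multiplication by $\lambda_g$. The next lemma is the analog for trees of the action on genus $0$ cones~\cite{Giv04}.

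\begin{lemma}\label{lemma:trees}
For any $t$ there exists $\widetilde t$ such that $R^{-1}(-z)J_{R.C}(t)=J_C(\widetilde t)$.
\end{lemma}
\begin{proof}
The class $\lambda_g$ factorizes over the vertices of a tree. Let $\widetilde t(\psi)$ be the sum of everything that can be attached to an input of the root vertex: an ordinary input, an extra input, or an edge with a subtree. Let $I(z)$ be the negative part of $J_C(\widetilde t)$. Genus $0$ vertices that are stable only because of extra inputs do not contribute to $I$, for dimensional reasons. Therefore
$$
J_{R.C}(t)=ze+t(-z)+[R(-z)I(z)]_-.
$$
The root of a subtree again has the inputs $\widetilde t$. Setting $\psi'=-z$ in the edge term, we get
$$
\widetilde t(-z)=R^{-1}(-z)t(-z)-z\big(1-R^{-1}(-z)\big)e-I(z)+R^{-1}(-z)[R(-z)I(z)]_-.
$$
It remains to add $ze+I(z)$ to both sides.
\end{proof}

Consider the trivial CohFT $C=1$. In genus $0$ it is classical that $J_1(t)|_{\eps=0}=\d_s^{-1}e^{E/z}|_{s=0}$, where $E(s)$ solves $E=s+\sum t_lE^l/l!$. The $\lambda_g$ theorem~\cite{FP03} can be written as $\int_{\oM_{g,m}}\lambda_g\prod\psi_i^{d_i}=b_g\int_{\oM_{0,m+2g}}\prod\psi_i^{d_i}$. So the genus $g$ part of $J_1(t)$ is obtained from the genus~$0$ part by applying $b_g\d_{t_0}^{2g}$, and
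\begin{gather}\label{eq:point}
z^{-1}J_1(t)=\Sigma_\eps(E).
\end{gather}
Here $E(0)$ is only known to be formally small. If the $\eps^0$ term of~\eqref{eq:point} has no negative powers of~$z$, then $E(0)=O(\eps^2)$, and the series belongs to $\cL_\eps$.

\subsection{The rule}

Let $(Y,\omega_Y,F)$ be a Landau--Ginzburg model of $c$, let $n\ge 1$, and let $K$ be an algebraically closed field containing $\cR$.

\begin{theorem}\label{theorem:BS}
Let $v\in V\otimes K[[y_1,\ldots,y_n]]$, $v(0)=0$. Suppose that the function $\Phi(p,y):=F(p,u+v(y))$ has a nondegenerate critical point at $(q_i,0)$. Then
$$
\langle G^\alpha\phi_\alpha\rangle_\Phi\in\cL_\eps,
$$
where $G$ and $\phi_\alpha$ are evaluated at $u+v(y)$.
\end{theorem}
\begin{proof}
Introduce a parameter $\rho$ and the classes
$$
\Theta_{g,\rho}(a):=\rho^{ng}\exp\Big(\rho^{-1}\sum_{l=1}^n\theta(a^l)\Big).
$$
By~\eqref{eq:Hain}, the class $\lambda_g\Theta_{g,\rho}$ is a polynomial in $\rho$. It equals $\lambda_g\Theta_g$ at $\rho=0$, and it equals $1$ in genus $0$. Let $J_\rho$, $S_u$, and $G_\rho$ be defined as in~\eqref{eq:J} and~\eqref{eq:G}, using the classes $\Theta_{g,\rho}$, the CohFT~$c^u$, and the function $v(y)$. We still have $J_\rho=zS_uG_\rho$. We will prove that
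$$
f_\rho:=\langle G_\rho^\alpha\phi_\alpha\rangle_{\Phi+\frac\rho2\sum y_l^2}\in\cL_\eps.
$$

The point $(q_i,0)$ is critical if and only if $v^{(i)}$ has no linear part. Regard the remaining Taylor coefficients of $v$ as independent variables. After removing a common square root, each equation of Lemma~\ref{lemma:equations} for $f_\rho$ becomes an identity between rational functions of $\rho$ and of finitely many of these variables. The denominators are powers of the Hessian determinant of the phase. At $v=0$ this determinant is $\rho^n\Delta_i$. So it is enough to prove the identities for invertible $\rho$, as power series in the coefficients of a polynomial $v$. They then hold wherever the Hessian is nondegenerate, in particular for $\rho=0$ and the given $v$.

\medskip

For a formal vector $v$ we have, at the point $q_i$,
$$
\big\langle e^{(F(u+v)-F(u))/z}\phi_\alpha(u+v)\big\rangle_{F(u)}=\Delta_i^{-1/2}\big(R^{-1}(-z)S_u(v)e_\alpha\big)^{(i)}.
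$$
Indeed, both sides agree at $v=0$ by~\eqref{eq:R}, and both satisfy the system $z\d_\beta h_\alpha=c^\gamma_{\alpha\beta}h_\gamma$, the left one by~\eqref{eq:Saito}. By~\eqref{eq:perturbation} and Fubini's theorem,
\begin{gather}\label{eq:Gaussian}
f_\rho=\frac{1}{z\sqrt{\rho^n\Delta_i}}\Big(R^{-1}(-z)\,e^{-\frac{z}{2\rho}\d_y^2}J_\rho\Big)^{(i)}\Big|_{y=0},\qquad\d_y^2:=\sum_l\frac{\d^2}{\d y_l^2}.
\end{gather}

Let $C$ be the $K[y]$-multilinear extension of $c^u$ to $A=V\otimes K[y]$. By the self-intersection formula for boundary divisors, $\exp(\theta(a)/\rho)$ is, on compact type, the sum over trees with the factors $e^{a_i^2\psi_i/2\rho}$ on the legs and $\frac{1-e^{a_D^2(\psi'+\psi'')/2\rho}}{\psi'+\psi''}$ on the edges. Together with the splitting axiom for $c^u$, this means that
$$
J_\rho=J_{R_\rho.C}(v)\big|_{\eps^2\mapsto\rho^n\eps^2},\qquad R_\rho^{-1}(z):=e^{\frac{z}{2\rho}\d_y^2}.
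$$
Apply Lemma~\ref{lemma:trees} to $R_\rho$ and set $y=0$. We see that $e^{-\frac{z}{2\rho}\d_y^2}J_\rho|_{y=0}$ has the form $J_{c^u}(t)$. Apply the lemma again, now to $R$, and take the $i$-th component. The $i$-th component of the topological part of $c^u$ is the trivial CohFT multiplied by $\Delta_i^g$. So the result is a series $J_1(\widetilde t)$ with $\eps^2$ replaced by $\rho^n\Delta_i\eps^2$. The $\eps^0$ term of $f_\rho$ has no negative powers of $z$. Hence~\eqref{eq:Gaussian}, \eqref{eq:point}, and~\eqref{eq:scaling} give $f_\rho\in\cL_\eps$.
\end{proof}

\section{Quantization of volume-preserving vector fields}

Throughout this section $Z$ is a connected smooth affine variety or Stein manifold of dimension $n\ge 2$, with a volume form $\omega$. We prove our first main result, Theorem~\ref{theorem:quantization}.

\subsection{Exact forms}

Let $\cP$ be the ring of polynomials in the derivatives of positive order of a function $W$ on $Z$, with coefficients in $\cO(Z)$. We call $W$ the {\it phase}. A {\it Morse point} is a jet of $W$ at a nondegenerate critical point. Let $\cS$ be either $\cP$, or $\cP[W]$ with the jets of some auxiliary divergence-free vector fields adjoined. Locally the first derivatives of $W$ are among the free generators of $\cS$, and coherent sheaves on $Z$ are acyclic. So the ring $\cS$ and the phase $\Phi=W$ have two properties:
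\begin{itemize}
\item[(P1)] an element of $\cS$ that vanishes at all Morse points has the form $B(\Phi)$, where $B$ is a vector field with coefficients in $\cS$;
\item[(P2)] an $(n-1)$-form $\beta$ with coefficients in $\cS$ such that $d\Phi\wedge\beta=0$ has the form $d\Phi\wedge\gamma$.
\end{itemize}
All derivatives along $Z$ are total derivatives. We write $f\equiv 0$, and call the form $e^{\Phi/z}f\omega$ {\it exact}, if $f=\dv B+z^{-1}B(\Phi)$ for a vector field $B$ with coefficients in $\cS[z^{\pm1}]$. For series in $\eps$ this is understood order by order. The following lemma uses only (P1) and (P2).

\begin{lemma}\label{lemma:exact}
\begin{enumerate}
\item If $f\in z^{-1}\cS[z^{-1}]$ and $\langle f\rangle_\Phi$ has no higher polar part at any Morse point, then $f\equiv z^{-1}P$ for some $P\in\cS$.
\item If $P\in\cS$ and $z^{-1}P\equiv0$, then $P=\sum_j\Phi^jX_j(\Phi)$ for finitely many divergence-free vector fields $X_j$ with coefficients in $\cS[\Phi]$.
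\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $f$ has a pole of order $l\ge 2$. Its leading coefficient vanishes at all Morse points, so it equals $B(\Phi)$. The relation $z^{-l}B(\Phi)\equiv-z^{1-l}\dv B$ lowers the order of the pole.

\medskip

(2) We have $z^{-1}P\omega=D\beta$, where $D:=d+z^{-1}d\Phi\wedge$ and $\beta=\sum z^j\beta_j$ is a Laurent polynomial. If its lowest index $j$ is negative, then $d\Phi\wedge\beta_j=0$. So $\beta_j=d\Phi\wedge\gamma$, and we can replace $\beta$ by $\beta-D(z^{j+1}\gamma)$. Thus we may assume that $\beta$ is a polynomial, and then
$$
P\omega=d\Phi\wedge\beta_0,\qquad d\beta_j+d\Phi\wedge\beta_{j+1}=0,\quad j\ge 0.
$$
The forms $\widetilde\beta_j:=\sum_{l\ge 0}\frac{\Phi^l}{l!}\beta_{j+l}$ are closed, and $\beta_0=\sum_j\frac{(-\Phi)^j}{j!}\widetilde\beta_j$. Define $X_j$ by $\iota_{X_j}\omega=\frac{(-1)^j}{j!}\widetilde\beta_j$.
\end{proof}

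\subsection{Quantum traces}

\begin{definition}
A {\it quantum trace} on $(Z,\omega)$ is a form
$$
T(W)=e^{W/z}Q\,\omega,\qquad Q=1+\sum_{g\ge1}\eps^{2g}Q_g,\quad Q_g\in z^{-1}\cP[z^{-1}],
$$
such that $\langle Q\rangle_W\in\cL_\eps$ at every Morse point.
\end{definition}

By Lemma~\ref{lemma:equations} this condition is a system of polynomial identities, so it also holds for Morse points with values in any $\mbC$-algebra. By~\eqref{eq:perturbation} we obtain the following principle.
\begin{itemize}
\item[($*$)] If $\widetilde W$ is a formal perturbation of a Morse jet $W$ that changes the critical value by $O(\eps^2)$, then the expansion of $T(\widetilde W)$ with respect to the phase $W$ belongs to $\cL_\eps$.
\end{itemize}
In particular, {\it Miura transformations} $W\mapsto W+\sum_{g\ge1}\eps^{2g}P_g$, $P_g\in\cP$, act on quantum traces. We say that a variation $\delta W$ {\it preserves} $T$ if the form $\delta T$ is exact.

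\begin{theorem}\label{theorem:quantization}
\begin{enumerate}
\item There is a quantum trace $T$ on $(Z,\omega)$. It is unique up to Miura transformations and exact forms.
\item For every $j\ge 0$ there is a series $\delta_{X,j}W=W^jX(W)+O(\eps^2)$, whose coefficients are differential polynomials in $W$ and $X$, linear in $X$, that preserves $T$ for all divergence-free vector fields $X$. For $X=\sum\lambda^jX_j$, where $\lambda$ is a spectral parameter, we put $\delta_X:=\sum\delta_{X_j,j}$.
\item A variation $\delta W\in\cS[[\eps^2]]$ preserves $T$ if and only if it equals $\delta_XW$ for a divergence-free vector field $X$ with coefficients in $\cS[W][\lambda][[\eps^2]]$. In particular, for any divergence-free vector fields $X,X'$ on $Z$ we have
$$
[\delta_X,\delta_{X'}]=\delta_{X''},\qquad X''=[X',X]+O(\eps^2),
$$
where the coefficients of $X''$ are differential polynomials in $X$, $X'$, and $W$.
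\end{enumerate}
\end{theorem}
\begin{proof}
{\it Uniqueness.} Suppose that two quantum traces agree below the order $\eps^{2g}$, up to exact forms, and let $f$ be the coefficient of $\eps^{2g}$ in their difference. By Lemma~\ref{lemma:equations}, $\langle f\rangle_W$ has no higher polar part. By Lemma~\ref{lemma:exact}, $f\equiv z^{-1}P$. The substitution $W\mapsto W+\eps^{2g}P$ in one of the traces removes this term, and we proceed by induction.

\medskip

{\it Existence.} If $\omega=d^ny$ in coordinates on $Z$, then Theorem~\ref{theorem:BS} for the trivial CohFT shows that
\begin{gather}\label{eq:flat trace}
T(W)=\Big(1+\frac Wz+\frac1z\sum_{2g-1+m>0}\frac{\eps^{2g}}{m!}\int_{\oM_{g,m+1}}\frac{\lambda_g}{z-\psi_0}\Theta_g(\d)\,W^{\otimes m}\Big)\omega
\end{gather}
is a quantum trace. Indeed, in this case $S=e^{W/z}$ and $Q=G$.

In general, suppose that $Q$ satisfies the equations of Lemma~\ref{lemma:equations} below the order $\eps^{2g}$. Consider the error in the equation of order $\eps^{2g}$, multiplied by the square root of the Hessian determinant. It is a polynomial in $z^{-1}$. Its coefficients are functions on the space of critical jets, with denominators that are powers of the Hessian determinant. We claim that the coefficient of the highest power of $z^{-1}$ has no denominator.

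This can be checked on an analytic polydisc where $\omega=d^ny$. There, the uniqueness argument gives a Miura transform of~\eqref{eq:flat trace} that agrees with $e^{W/z}Q\omega$ below the order $\eps^{2g}$, up to exact forms. The error is the higher polar part of $\langle f\rangle_W$, where $f$ is the coefficient of $\eps^{2g}$ in the difference. Lower the pole of $f$, as in Lemma~\ref{lemma:exact}, for as long as its order is at least $2$ and its leading coefficient vanishes on critical jets. Then either the error is zero, or its leading coefficient is the restriction of that of $f$. This proves the claim.

Since $Z$ is affine or Stein, the leading coefficient of the error extends to an element of $\cP$. Subtracting the corresponding term from $Q_g$ lowers the order of the pole of the error. After finitely many steps the error vanishes. This proves (1).

\medskip

(2) At the order $\eps^0$ the variation $W^jX(W)$ preserves $T$, because $z^{-1}W^je^{W/z}$ is the $W$-derivative of $e^{W/z}$ times a polynomial in $W$ and $z$. Suppose that $\delta T$ is exact below the order $\eps^{2g}$, and let $e^{W/z}f\omega$ be its coefficient of $\eps^{2g}$. Then $f\in z^{-1}\cS[z^{-1}]$. Apply ($*$) to $\widetilde W=W+\kappa\,\delta W$, where $\kappa^2=0$. This is allowed, since $X(W)$ vanishes at a critical point. The resulting expansion does not depend on $\kappa$ below the order $\eps^{2g}$. By Lemma~\ref{lemma:equations}, $\langle f\rangle_W$ has no higher polar part. So $f\equiv z^{-1}P$, where we can take $P$ linear in $X$, and we subtract $\eps^{2g}P$ from $\delta W$.

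\medskip

(3) The exactness of $\delta_XT$ is an identity in the jets of $W$ and of a divergence-free field $X$. So it remains true if $X$ depends on $W$. Conversely, if $\delta W=\eps^{2g}P+O(\eps^{2g+2})$ preserves $T$, then $z^{-1}P\equiv0$. By Lemma~\ref{lemma:exact}, $P=\sum W^jX_j(W)$. Subtract $\eps^{2g}\sum\delta_{X_j,j}W$ and repeat. For the last statement, note that variations commute with $d$. Hence $[\delta_X,\delta_{X'}]-\delta_{[X',X]}$ preserves $T$, and it is $O(\eps^2)$.
\end{proof}

The {\it quantum Nambu bracket} is $\{f_1,\ldots,f_{n-1},W\}_\eps:=\delta_XW$, where $X(W)\,\omega=df_1\wedge\ldots\wedge df_{n-1}\wedge dW$. Part (3) takes the place of the fundamental identity of~\cite{Tak94}.

\begin{remark}
The deformation is nontrivial: no quantum trace is preserved by all the classical variations $X(W)$, so no Miura transformation makes $\delta_X$ classical. Indeed, let $e^{W/z}M$ be the variational derivative of such a trace. The invariance gives $dM\wedge dW=0$ for all $W$. Looking at the highest derivatives, we see that $M$ depends only on $z$ and $\eps$. Since $Q\equiv zM$, we get $\langle Q\rangle_W=zM\langle1\rangle_W$, which contradicts the formula for $\Pi_1$.
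\end{remark}

\begin{remark}\label{remark:product}
Let $Z=Y\times\mbC$ and $\omega=\omega_Y\wedge dx$. By~\eqref{eq:scaling}, the conditions defining a quantum trace are invariant under $(x,\eps)\mapsto(ax+b,a\eps)$. All the choices in the proof can be made invariantly. So we can assume that $T$ and $\delta_X$ do not depend on $x$ explicitly, and that $Q_g$ contains exactly $2g$ derivatives with respect to $x$.
\end{remark}

\subsection{An explicit formula}

\begin{proposition}\label{proposition:explicit}
For the trace~\eqref{eq:flat trace} one can take
$$
\delta_{X,j}W=j!\sum_{2g+m>0}\frac{\eps^{2g}}{m!}\dv\Big(\int_{\oM_{g,m+2}}\lambda_g\psi_1^j\,\Theta_g(\d)\,X\otimes W^{\otimes m}\Big).
$$
\end{proposition}
\begin{proof}
Only $m=j+1+(n-2)g$ contributes, and the genus $0$ term is $W^jX(W)$. On compact type, for integer vectors $a_i$, the class $\Theta_g$ is the pullback of the zero section of the $n$-th fiber power of the universal Jacobian. So the polynomial $\lambda_g\Theta_g$ is $\mathrm{SL}_n$-invariant. The jets of divergence-free vector fields are spanned by the $\mathrm{SL}_n$-translates of the fields $X=e^{a\cdot y}\d/\d y_n$, $a\in\mathbb Z^{n-1}\times\{0\}$, and it is enough to consider these.

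The products $\prod_{l<n}\DR_g(a^l)$ form a partial CohFT with basis $e^{a\cdot y}$, $a\in\mathbb Z^{n-1}$. Its DR Hamiltonians commute (\cite{Bur15}; see~\cite[Section~3]{BR21} for partial CohFTs of infinite rank). Take $y_n$ as the spatial variable. Then our formula is $j!$ times a flow of this hierarchy, and the coefficients of $\int T$ are the conserved quantities attached to the unit. So the variational derivative of $\delta_{X,j}T=e^{W/z}f\omega$ with respect to $W$ vanishes. This implies $(\frac{\d}{\d W}+z^{-1})f\equiv0$. The operator $\frac{\d}{\d W}+z^{-1}$ is invertible on polynomials in $W$ and commutes with $D=d+z^{-1}dW\wedge$. Hence $f\equiv 0$.
\end{proof}

Since $\int_{\oM_{1,n+1}}\lambda_1\Theta_1=\frac1{24}\det(a_1,\ldots,a_n)^2$, we obtain formula~\eqref{eq:first order}. For $n=2$ we have $\int_{\oM_{g,3}}\lambda_g\Theta_g=\frac{\det(a_1,a_2)^{2g}}{2^{2g}(2g+1)!}$ by~\cite[Theorem~2.1]{BR21}. So, if $X$ is the Hamiltonian vector field of a function $A$, then $\delta_XW$ is the Moyal bracket $\eps^{-1}(A*W-W*A)$.

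\section{Lax equations in all genera}

We now prove our second main result. Let $(Y,\omega_Y,F)$ be a Landau--Ginzburg model of a CohFT~$c$, with $k\ge 1$. Choose $T$ and $\delta_X$ on $Z=Y\times\mbC$ as in Remark~\ref{remark:product}. In this section $G$ denotes the vector~\eqref{eq:G} for one spatial variable $x$.

\subsection{Conservation laws and exact forms}

Consider the ring $\cB:=\cO[u^1][u^\alpha_l,\ l\ge1]$ with the phase $\Phi=F$. We have $\d_xF=u^1_1+\sum_{\alpha\ge 2}\phi_\alpha u^\alpha_1$. This is not a zero divisor modulo $d_YF$, which gives~(P2).

The quotient of $\cB$ by all the first derivatives of $F$ is a polynomial ring over $\Jac$. By conditions~(1) and~(3) of Definition~\ref{definition:LG}, it embeds into a product of $N$ fields. At the $i$-th of these points the Hessian determinant of $F$ on $Z$ equals $\Delta_iu^1_2$ plus terms without $u^1_2$, so it is nonzero. We take these $N$ points as the Morse points. Then (P1) holds, and Lemma~\ref{lemma:exact} applies to $\cB$.

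\medskip

For a flow $\d_tu=U$, $U\in V\otimes\cA$, define the operator $\nabla_t:=\d_t+z^{-1}U\circ$ on $V\otimes\cA[z^{\pm1}]$. In particular, $\nabla_x=\d_x+z^{-1}u_x\circ$. By the equation for $S$ and by~\eqref{eq:Saito},
\begin{gather}\label{eq:nabla}
\d_t(Sh)=S\nabla_th,\qquad\d_t\big(e^{F/z}h^\alpha\phi_\alpha\big)\omega_Y=e^{F/z}(\nabla_th)^\alpha\phi_\alpha\,\omega_Y+d_Y\big(e^{F/z}\beta\big),
\end{gather}
for a form $\beta$ with coefficients in $\cB[z^{\pm1}]$.

\begin{lemma}\label{lemma:conservation}
For $h\in V\otimes\cA[z^{\pm1}]$ the following conditions are equivalent:
\begin{itemize}
\item[(a)] $h=\nabla_x\Xi$ for some $\Xi\in V\otimes\cA[z^{\pm1}]$;
\item[(b)] all the coefficients of $Sh$ are total $x$-derivatives;
\item[(c)] $h^\alpha\phi_\alpha\equiv0$.
\end{itemize}
\end{lemma}
\begin{proof}
By~\eqref{eq:nabla}, (a) implies (b) and (c). Put
$$
w:=\Big(\frac{\d}{\d u^1}+z^{-1}\Big)h+\sum_{l\ge1}(-\nabla_x)^l\frac{\d h}{\d u^1_l}.
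$$
The operator $\frac{\d}{\d u^1}+z^{-1}$ commutes with $\nabla_x$. It is invertible, because the elements of $\cA$ are polynomial in $u^1$. So (a) follows from $w=0$.

The variational derivative of $Sh$ with respect to $u^1$ is $Sw$. Hence (b) implies $w=0$. Assume~(c), and apply the same variational derivative to $e^{F/z}h^\alpha\phi_\alpha$. It kills total $x$-derivatives and commutes with $d_Y$. By~\eqref{eq:nabla} we get
$$
w^\alpha\phi_\alpha\,\omega_Y=(zd_Y+d_YF\wedge)\sum_{j\ge l}z^j\beta_j
$$
for some $l$ and some forms $\beta_j$. The $\phi_\alpha$ are a basis of $\Jac$, so $w=O(z^{l+1})$ and $d_YF\wedge\beta_l=0$. Then $\beta_l=d_YF\wedge\gamma$, and we can remove $\beta_l$ by changing $\beta_{l+1}$. Repeating this, we get $w=0$.
\end{proof}

\subsection{The Lax description}

\begin{theorem}\label{theorem:Lax}
There is a series $W=F+\sum_{g\ge1}\eps^{2g}W_g$, with $W_g\in\cB$ of degree $2g$, that has the following properties.
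\begin{enumerate}
\item The trace of $W$ gives the Hamiltonians: the form $T(W)-e^{F/z}G^\alpha\phi_\alpha\,\omega$ is exact.
\item A flow $\d_tu=U$, $U\in V\otimes\cA[[\eps^2]]$, satisfies a Lax equation
$$
\frac{\d W}{\d t}=\delta_XW,
$$
for some divergence-free vector field $X$ on $Y\times\mbC$ with coefficients in $\cB[\lambda][[\eps^2]]$, if and only if it is a linear combination of the flows of the DR hierarchy. The coefficients of the combination lie in $\mbC[[\eps^2]]$, and it is finite at each order in $\eps$.
\item The Lax equation determines the flow.
\end{enumerate}
After the Miura transformation $u\mapsto w$, this is a Lax description of the Dubrovin--Zhang hierarchy of $c$.
\end{theorem}
\begin{proof}
(1) Suppose that $W_1,\ldots,W_{g-1}$ are chosen so that the difference is exact below the order~$\eps^{2g}$. Let $e^{F/z}f\omega$ be its coefficient of $\eps^{2g}$. Then $f\in z^{-1}\cB[z^{-1}]$ has degree $2g$. At each Morse point of $\cB$ the expansions of both forms belong to $\cL_\eps$, the first by ($*$) and the second by Theorem~\ref{theorem:BS} with $n=1$. They agree below the order $\eps^{2g}$. By Lemma~\ref{lemma:equations}, $\langle f\rangle_F$ has no higher polar part. By Lemma~\ref{lemma:exact}, $f\equiv z^{-1}P$, where $P$ can be taken of degree $2g$. We put $W_g:=-P$.

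\medskip

(2) By part (1) and~\eqref{eq:nabla}, for any flow the form $\d_tT(W)$ differs from $e^{F/z}(\nabla_tG)^\alpha\phi_\alpha\,\omega$ by an exact form.

Consider a flow of the DR hierarchy. The coefficients of $\d_tJ=zS\nabla_tG$ are total $x$-derivatives. By Lemma~\ref{lemma:conservation}, the form $\d_tT(W)$ is exact. Suppose that we have found $X$ such that
$$
\d_tW-\delta_XW=\eps^{2g}P+O(\eps^{2g+2}),
$$
starting with $g=0$ and $X=0$. The variation of $T$ in this direction is exact, so $z^{-1}P\equiv0$. By Lemma~\ref{lemma:exact}, $P=\sum F^jX_j(F)$ with divergence-free $X_j$. We add $\eps^{2g}\sum\lambda^jX_j$ to $X$ and continue. This gives the Lax equation.

\medskip

Conversely, suppose that a flow satisfies a Lax equation. Then $\d_tT(W)$ is exact. Let $U_0$ be the lowest nonzero coefficient in the $\eps$-expansion of $U$. Since $G=e_1+O(\eps^2)$, Lemma~\ref{lemma:conservation} gives $z^{-1}U_0=\nabla_x\sum z^j\Xi_j$. The operator $u_x\circ$ is injective, because its determinant is monic in $u^1_1$. Hence $\Xi_j=0$ for $j<0$, and
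\begin{gather}\label{eq:chain}
U_0=u_x\circ\Xi_0,\qquad\d_x\Xi_j=-u_x\circ\Xi_{j+1},\quad j\ge 0.
\end{gather}
The last nonzero vector $\Xi_d$ is therefore constant. On the other hand, at $\eps=0$ the flow $\d/\d t^\beta_d$ is $u_x\circ\xi_{\beta,d}$, where
$$
\xi_{\beta,0}=e_\beta,\qquad\xi_{\beta,d}=\eta^{\alpha\mu}\frac{\d g_{\beta,d-1}}{\d u^\mu}\Big|_{\eps=0}e_\alpha,\qquad\d_x\xi_{\beta,d}=u_x\circ\xi_{\beta,d-1},\qquad d\ge 1.
$$
It satisfies~\eqref{eq:chain} with $\Xi_j=(-1)^j\xi_{\beta,d-j}$. Subtracting a linear combination of these flows lowers~$d$. By induction, $U_0$ is a finite linear combination of the dispersionless flows. We subtract from $U$ the same combination of the full flows, multiplied by the appropriate power of $\eps$. The difference again satisfies a Lax equation and has higher order in $\eps$, so we can repeat the argument.

\medskip

(3) We have $\d_tW=U^\alpha\phi_\alpha$ up to terms of higher order in $\eps$, and the $\phi_\alpha$ are linearly independent over $\cA$. So the map $U\mapsto\d_tW$ is injective.
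\end{proof}

\begin{remark}
For singularities the spectral parameter is not needed. If $Y$ is $\mbC^k$ or a ball, $k\ge2$, then by the Poincar\'e lemma along $Y$ every closed $k$-form with coefficients in $\cB$ equals $d\gamma$. Since $F^jdF\wedge d\gamma=dF\wedge d(F^j\gamma)$, we can take $X$ independent of $\lambda$ at each step. Every flow is then given by~\eqref{eq:Lax} with a single divergence-free vector field, and with $\delta_X$ as in Proposition~\ref{proposition:explicit}.
\end{remark}

\begin{example}
For $W=\frac{p^2}{2}+u$ and $X=(p^2+u)\d_x-pu_x\d_p$, formula~\eqref{eq:first order} has no further terms, and~\eqref{eq:Lax} is the KdV equation $u_t=uu_x+\frac{\eps^2}{12}u_{xxx}$. More generally, for $k=1$ and a Hamiltonian vector field $X$, Equation~\eqref{eq:Lax} is Equation~\eqref{eq:GD} for the operator $L$ with Weyl symbol~$W$.
\end{example}

\end{document}
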